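# Finiteness of non-simple fibres in pencils of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a semistable family of abelian varieties of dimension $g\ge3$ over $\mathbb P^1$, with Zariski dense monodromy, has only finitely many complex fibres with an endomorphism outside $\mathbb Z$. For odd $g$ this is the full Zilber–Pink conjecture for the corresponding curves in $\mathcal A_g$. The result applies to Lefschetz pencils and to the curves $y^2=f(x)(x-t)$. The proof rests on a polynomial height bound and on a linear independence measure for $p$-adic toric periods.

## 1. Introduction

### 1.1 Results

Let $f$ be a squarefree polynomial and let $J_t$ be the Jacobian of $y^2=f(x)(x-t)$. Ellenberg, Elsholtz, Hall and Kowalski [EEHK] proved that $J_t$ is geometrically simple for all but finitely many $t$ in a given finitely generated field. Their Question 2 asks for an absolute bound on the number of exceptional $t\in\mathbb C$ when $\deg f\ge6$. They point out that even finiteness is unclear, and that it should fail in genus two. We prove finiteness.

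**Theorem 1.** *Let $f\in\mathbb C[x]$ be squarefree of degree at least $6$. Then $\operatorname{End}J_t=\mathbb Z$, and in particular $J_t$ is simple, for all but finitely many $t\in\mathbb C$.*

Let $A\to U$ be a polarized abelian scheme of relative dimension $g$ over a smooth curve. Call it **admissible** if its monodromy is Zariski dense in $\mathrm{Sp}_{2g}$ and if, after a finite base change, it extends to a semiabelian scheme $\mathcal G$ over the smooth completion $C$ of $U$ such that:

- **(A1)** some fibre of $\mathcal G$ is not proper;
- **(A2)** the first step of the Harder–Narasimhan filtration of the Hodge bundle $\omega=(\operatorname{Lie}\mathcal G)^\vee$ has the form $L\otimes W$, with $L$ a line bundle and $W$ a vector space.

When $C=\mathbb P^1$, both conditions are automatic.

**Theorem 2.** *If $A\to U$ is admissible over $\mathbb C$ and $g\ge3$, then $\operatorname{End}A_s=\mathbb Z$ for all but finitely many $s\in U(\mathbb C)$.*

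**Corollary 3.**

1. *The conclusion of Theorem 2 holds whenever $g\geq 3$, $U\subset\mathbb P^1$, the monodromy is Zariski dense, and at most two local monodromies are not unipotent.*
2. *It holds for the vanishing parts of the Jacobians in any Lefschetz pencil on a smooth projective complex surface, provided they have dimension at least $3$. For example, a Lefschetz pencil of plane curves of degree at least $4$ has only finitely many members with non-simple Jacobian.*
3. *If $g\ge3$ is odd, the image in $\mathcal A_g$ of a principally polarized admissible family meets the union of all proper special subvarieties in a finite set. Thus the Zilber–Pink conjecture holds for this curve.*

The arithmetic core of the paper is the following bound.

**Theorem 4.** *Let $A\to U$ be admissible over a number field $K$, with $g\ge2$, and let $h$ be an ample Weil height on $C$. There is a constant $c$ such that every $s\in U(\overline{\mathbb Q})$ with $\operatorname{End}A_s\ne\mathbb Z$ satisfies*
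$$h(s)\le c\,[K(s):\mathbb Q]^c,\qquad |\operatorname{disc}\operatorname{End}A_s|\le c\,[K(s):\mathbb Q]^c .$$

### 1.2 Previous work

Finiteness among parameters of *bounded degree* is due to Ellenberg–Hall–Kowalski [EHK] and Cadoret–Tamagawa [CT]. Without a degree bound, the best results known to me are these.

- Building on André [An1], Daw and Orr [DO] proved large Galois orbits for unlikely endomorphisms on curves with a *totally* degenerate fibre. For $g\geq3$ they deduced finiteness of simple fibres with extra endomorphisms of Albert types I and II.
- Papas [Pa1] and Urbanik [Ur] allow a fibre of toric rank at least two. They treat restricted classes of endomorphisms, for example fibres with a CM factor.
- Recent preprints prove Zilber–Pink, with no boundary hypothesis, for curves over $\overline{\mathbb Q}$ in $\mathcal A_2$ [OAI] and for curves in $Y(1)^3$ [Pa2].
- In $\mathcal A_3$, Daw and Papas [DP] treat cubes of elliptic curves on certain curves, assuming a Lang–Trotter conjecture.

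The degenerate fibres in Theorem 1 and in Lefschetz pencils have toric rank at most one, so these results do not give our conclusions. Theorem 2 allows any positive toric rank and covers all endomorphism algebras. For $g=2$, Theorem 4 also covers intersections with Humbert surfaces, which [DO] had to exclude.

We do not prove the uniformity in $f$ asked for in [EEHK], nor Zilber–Pink for arbitrary curves in $\mathcal A_g$.

### 1.3 Method

An endomorphism of $A_s$ has small norm on $\omega_s$ at every place. By (A2), it therefore has an eigenform whose height is only *logarithmic* in $h(s)$. This step is related to the asymmetry argument of Habegger and Pila [HP1].

Lower bounds for linear forms in periods then keep $s$ away from a degenerate fibre at any fixed place, in the spirit of [An2]. At bad finite places this requires a new estimate, Theorem 6.

At the remaining places, the monodromy pairing gives a single linear relation among toric periods. Such periods were used at finite places in [DO] and [Ur]. An elementary variant of the Bombieri–André method [An1] turns the relation into Theorem 4, and the Pila–Zannier strategy gives finiteness.

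Heights are absolute and logarithmic. The constants $c$, and those implied by $\ll$, depend only on the fixed data and may change from line to line.

## 2. Linear forms in periods

Embed $\overline{\mathbb Q}$ in $\mathbb C_v=\mathbb C$ or $\mathbb C_p$. Call a subset of $\mathbb C_v$ **tame** if for any finitely many of its elements $\theta_i$ there is a constant $c$ with the following property. Whenever $d,H\ge2$, and the $\beta_i$ have height at most $H$ and lie in a number field of degree at most $d$,
$$\sum\beta_i\theta_i=0\qquad\text{or}\qquad\Big|\sum\beta_i\theta_i\Big|\ge\exp(-(dH)^c).$$
The $\overline{\mathbb Q}$-span of a tame set is tame.

In this section $G$ ranges over commutative algebraic groups over $\overline{\mathbb Q}$. Coordinates on $\operatorname{Lie}G$ refer to a $\overline{\mathbb Q}$-basis.

**Theorem 5** (Philippon–Waldschmidt [PW]; see also [Gau]). *The coordinates of the vectors $y\in\operatorname{Lie}G(\mathbb C)$ with $\exp_G y\in G(\overline{\mathbb Q})$ form a tame subset of $\mathbb C$.*

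**Theorem 6.** *The coordinates of the vectors $\ell=d\chi(u\,\partial_u)$, where $\chi:\mathbb G_m^{\rm an}\to G^{\rm an}$ is a rigid analytic homomorphism over $\mathbb C_p$, form a tame subset of $\mathbb C_p$.*

These vectors are not given as logarithms of algebraic points, so the usual $p$-adic estimates do not apply. Transcendence for Tate curves goes back to Bertrand [Be]. Our proof adapts the periodic case of [PW], using an interpolation determinant in Laurent's manner.

*Proof.* By taking products, it suffices to treat one $\chi$. Replace $G$ by the smallest $\overline{\mathbb Q}$-subgroup containing the image of $\chi$. Then $G$ is connected. It has no quotient $\mathbb G_a$, because analytic homomorphisms $\mathbb G_m\to\mathbb G_a$ are trivial. The case $n=\dim G\le1$ is Liouville's inequality, so assume $n\ge2$. Embed $G$ in $\mathbb P^m$ with origin $(1:0:\dots:0)$.

**Step 1. Every connected subgroup $G'\subsetneq G_{\mathbb C_p}$ satisfies**
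$$\operatorname{dist}(\ell,\operatorname{Lie}G')\gg(\deg G')^{-1}.\tag{1}$$

Let $B$ be the maximal abelian quotient of $G$. Fix a Euclidean norm on the lattice $\Gamma=\operatorname{Hom}(G,B\times\mathbb G_m)$. We first find a nonzero $\psi\in\Gamma$ that kills $G'$ and has $\|\psi\|\ll\deg G'$.

Suppose the image $B'$ of $G'$ in $B$ is a proper subvariety. Bézout's theorem gives $\deg B'\ll\deg G'$. The orthogonal projector with kernel $B'$ becomes an endomorphism of $B$ after multiplication by the exponent of the polarization induced on $B'$. This gives $\psi$.

Otherwise $G/G'$ is affine, hence a torus, and equals $T/(T\cap G')$ for the maximal torus $T$ of $G$. The group $T\cap G'$ lies in a hypersurface of $T$ of degree $\ll\deg G'$. By linear independence of characters, two distinct monomials in its equation agree on $T\cap G'$. Their ratio defines $\psi$. The norm bound holds because restriction of characters from $G$ to $T$ is injective.

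Now $\psi\chi$ is nontrivial, by minimality of $G$. Analytic homomorphisms $\mathbb G_m\to B\times\mathbb G_m$ are exactly the cocharacters of the torus in Raynaud's uniformization ([BL, §1], [Che]). The Lie algebra of this torus embeds in $\operatorname{Lie}(B\times\mathbb G_m)$. So $d\psi(\ell)$ is a nonzero integer combination, of size $\ll\|\psi\|$, of fixed $\mathbb C_p$-independent vectors. Its $p$-adic norm is therefore $\gg\|\psi\|^{-1}$. The $p$-adic operator norm of $d\psi$ is bounded on $\Gamma$, and (1) follows.

**Step 2. Growth and normalizations.** Line bundles on $\mathbb G_m^{\rm an}$ are trivial. Hence $\chi$ is given by a vector $f=(f_0,\dots,f_m)$ of Laurent series converging on $\mathbb C_p^\times$, without common zero, with $f_0(1)=1$. Let $\varphi(r)$ be the logarithm of its Gauss norm at radius $e^r$.

Represent doubling near the origin by a vector $\mathbf D$ of forms of some degree $b$. Then $\mathbf D(f(u))=k(u)f(u^2)$ with $k$ analytic and nonzero. Bounding the Gauss norm of $k$ from below by one of its terms gives $\varphi(2r)\le b\varphi(r)+O(1+|r|)$. By iteration, for some $\kappa\ge2$,
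$$\varphi(r)\le c(1+|r|)^\kappa.\tag{2}$$

Let $Y(y)=(1,Y_1(y),\dots,Y_m(y))$ be the formal exponential of $G$. Represent addition near $(0,0)$ by a vector $\mathbf A$ of forms of bidegree $(a,a)$, normalized so that $\mathbf A_0$ equals $1$ at the origin. Scale the basis of $\operatorname{Lie}G$ by a power of $p$, and put $u=\exp(\varpi t)$ with $\varpi$ a high power of $p$. We may then assume that $|\varpi\ell|\le1$ and that the series
$$Y(y),\qquad u^{\pm1},\qquad \nu(t,y)^{\pm1},\quad\text{where }\nu=\mathbf A_0(f(u),Y(y)),$$
have $p$-adically integral coefficients in $t$ and $y$. We have
$$\mathbf A(f(u),Y(y))=\nu(t,y)\,Y(t\varpi\ell+y).\tag{3}$$

**Step 3. The zero estimate.** After dividing by its largest coefficient and permuting coordinates, the given linear form is $\beta=y_n-\sum_{i<n}\beta_iy_i$ with $|\beta_i|\le1$. Let $V=\ker\beta$, with coordinates $y_1,\dots,y_{n-1}$. Put $D=\lceil(dH)^{c_0}\rceil$ with $c_0$ large. Suppose, for a contradiction, that
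$$\varepsilon:=|\beta(\ell)|\le\exp(-D^{n+2}).$$

Choose $N\asymp D^n$ monomials of degree $D$ forming a basis modulo the ideal of $G$. Let $\mathcal P$ be their span, with the maximum norm.

Philippon's zero estimate [Ph, Théorème 2.1] gives the following. If $0\ne P\in\mathcal P$ and $P(Y)|_V$ has order at least $M\ge1$ at $0$, then some connected subgroup $G'\ne G$, of dimension $n'$, satisfies
$$M^\sigma\,(\deg G')\,D^{n'}\ll D^n,\qquad\sigma=\dim V/(V\cap\operatorname{Lie}G').\tag{4}$$
If $M\ge D^{n+1}$, then $\sigma=0$. So $V=\operatorname{Lie}G'$, and (1) gives $\varepsilon\gg D^{-n}$, which is impossible.

We may therefore let $M<D^{n+1}$ be the largest order that occurs, and fix $G'$ as in (4). The map $J$ sending $P$ to the terms of degree at most $M$ of $P(Y)|_V$ is injective. Hence $M\gg D^{n/(n-1)}$.

If $\operatorname{Lie}G'\not\subset V$, then $\sigma=n-n'$ and (4) gives $M\ll D$, which is false. Thus $\operatorname{Lie}G'\subset V$ and $\sigma=n-1-n'$.

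**Step 4. The map $J$ is close to a map of small rank.** Choose $\ell'\in V$ with $|\ell-\ell'|=\varepsilon$. By (1) and (4), there is a hyperplane $V'$ of $V$, containing $\operatorname{Lie}G'$, with $\operatorname{dist}(\ell',V')\gg D^{-n}$. Use orthonormal coordinates $y'$ on $V'$.

The isomorphism $(t,y')\mapsto t\varpi\ell'+y'$ onto $V$ has inverse of norm $\ll D^n$. So $J(P)$ is obtained from the $M$-jet of $P(Y(t\varpi\ell'+y'))$ by a linear map of norm $e^{O(M\log D)}$. Replacing $\ell'$ by $\ell$ changes this jet by at most $\varepsilon\|P\|$.

By (3),
$$P(Y(t\varpi\ell+y'))=\nu^{-D}\sum_{j\in\mathbb Z}u^jP_j(Y(y')),\tag{5}$$
where the $P_j$ are forms of degree $aD$ depending linearly on $P$. Take $r=D^{1/(n\kappa)}$, so that $Dr^\kappa\ll M$. Fix a small constant $\theta>0$. By (2), for $|j|>\theta M$ and $D$ large,
$$\|P_j\|\le\|P\|\exp(cDr^\kappa-|j|r)\le\|P\|\,e^{-\theta Mr/2}.$$

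To count the remaining terms, write $V'=\operatorname{Lie}G'\oplus V''$, where $\dim V''=\sigma-1$, and accordingly $y'=y^{(1)}+y^{(2)}$. For a form $F$ of degree $aD$, the series $F(Y(y'))$ equals
$$F\big(\mathbf A(Y(y^{(1)}),Y(y^{(2)}))\big)$$
up to a unit independent of $F$. In this expression, the coefficient of each monomial in $y^{(2)}$ is the restriction to $G'$ of a form of degree $a^2D$. By Chardin's bound for Hilbert functions [Cha], such restrictions span a space of dimension $\ll(\deg G')D^{n'}$.

Hence the terms of (5) with $|j|\le\theta M$ define a map into $M$-jets of rank
$$\ll\theta M\cdot M^{\sigma-1}(\deg G')D^{n'}\ll\theta D^n .$$
Choose $\theta$ so that this rank is at most $N/2$. We obtain
$$J=J_0+J_1,\qquad\operatorname{rank}J_0\le N/2,\qquad\|J_1\|\le e^{-\theta Mr/4}.$$
Since $\|J\|\le1$, also $\|J_0\|\le1$.

**Step 5. Liouville's inequality.** Let $\Delta$ be a nonzero $N\times N$ minor of $J$. Expanding by columns gives $\log|\Delta|\le-\theta MrN/8$.

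The invariant derivations preserve a finitely generated algebra of functions regular at the origin. So the coefficients of order at most $M$ of the monomials of degree $D$ in $Y$ lie in a fixed number field. They have common denominator $a_0^MM!$ for a fixed integer $a_0$, and their conjugates have size $e^{O(M+D)}$.

Thus $\Delta$ has degree $\ll d$ and height $\ll NM(H+\log D)$. Liouville's inequality gives
$$D^{1/(n\kappa)}=r\ll d(H+\log D),$$
which is false for large $c_0$. ∎

**Lemma 7.** *Let $\Psi_1,\dots,\Psi_n$ be power series converging on a disc about $0$ in $\mathbb C_v$, whose coefficients form a tame set. Let $\beta_i,d,H$ be as in the definition of tameness. If $\Psi=\sum\beta_i\Psi_i$ is not identically zero and vanishes at $\xi\ne0$, then $-\log|\xi|\le(dH)^c$.*

*Proof.* The order at $0$ is bounded on the nonzero elements of a finite-dimensional space of power series. So the leading coefficient of $\Psi$ has absolute value at least $\exp(-(dH)^c)$. Its $j$-th coefficient has absolute value at most $e^{dH}c^{j+1}$. Compare the leading term at $\xi$ with the tail. ∎

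## 3. Periods near a degenerate fibre

Let $A$ be admissible over a number field $K$. Admissibility and the height bound are unaffected by isogeny and finite base change, since Harder–Narasimhan filtrations commute with finite pull-back in characteristic zero. We may therefore assume that $A$ is principally polarized with full level $8$ structure. By Gabber's lemma [De2], we may also assume that $\mathcal G$ extends to a semiabelian scheme over a normal proper flat model $\mathcal X$ of $C$ over $\mathcal O_K$. Put $\mathcal T=\operatorname{Lie}\mathcal G$.

Enlarging $K$, fix $o\in C(K)$ such that $\mathcal G_o$ has a nontrivial split maximal torus. Let $X$ be its cocharacter lattice, and let $z\in K(C)$ be a local parameter at $o$.

Let $G_k$ be the Weil restriction to $K$ of the restriction of $\mathcal G$ to $K[z]/z^k$. It is an extension of $\mathcal G_o$ by a vector group, with Lie algebra $\mathcal T\otimes K[z]/z^k$.

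Homomorphisms from a torus to a smooth commutative group scheme lift uniquely through nilpotent thickenings (SGA 3, IX.3.6). So each $\delta\in X$ lifts to $\mathcal G$ modulo every $z^k$. The derivative of this lift is an element $\ell_\delta\in\mathcal T\otimes K[[z]]$.

Regard Grothendieck's monodromy pairing at $o$ as a positive definite symmetric tensor $Q\in X\otimes X$. Let $\mathcal E\subset\mathcal T\otimes\mathcal T$ be the bundle of symmetric tensors, and put
$$q=(\ell\otimes\ell)(Q)\in\mathcal E\otimes K[[z]].$$

### 3.1 Archimedean places

Fix an embedding $K\subset\mathbb C$ and a small disc $D_v$ about $o$. Let $\Lambda$ be the integral first homology of the fibres over the slit disc, and let $1+N$ be the local monodromy. Each $\gamma\in\Lambda$ defines a period $\pi_\gamma(z)\in\mathcal T_z$.

The classical description of a semistable degeneration gives $N\Lambda\subset X\subset\ker N$ and
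$$\pi_\delta=2\pi i\,\ell_\delta\quad(\delta\in X),\qquad\pi_\gamma=p_\gamma+\ell_{N\gamma}\log z,\tag{6}$$
with $p_\gamma$ holomorphic at $0$. The first equality holds because both sides, modulo $z^k$, are periods of $G_k$ lifting the same period of $\mathcal G_o$.

In a suitable symplectic basis the period matrix is
$$\tau(z)=\tau_0(z)+S\,\frac{\log z}{2\pi i}.\tag{7}$$
Here $\tau_0$ is holomorphic, $S\equiv0\pmod 8$ is positive semidefinite, and $\operatorname{Im}\tau_0(0)+tS>0$ for large $t$.

For an endomorphism $e$ of a fibre, put $\|e\|^2=\operatorname{Tr}(ee^\dagger\mid H_1)$, where $\dagger$ is the Rosati involution. This is the Hilbert–Schmidt norm for the Hodge metric. By (7), the matrices of $e$ on $\Lambda$ and in a local frame of $\omega$ have entries
$$\ll\|e\|\,\big(1+\big|\log|z|\big|\big).\tag{8}$$
The same estimate holds near every other point of $C$, with no logarithm where $\mathcal G$ is proper.

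**Lemma 8.** *No nonzero rational section of $\mathcal E^\vee$ annihilates $q$.*

*Proof.* By (6), $q$ is a constant multiple of the image of the flat tensor $Q$ under the surjection $\operatorname{Sym}^2\Lambda_{\mathbb C}\to\mathcal E_z$. A rational section annihilating $q$ annihilates the images of all monodromy translates of $Q$. These translates span the irreducible representation $\operatorname{Sym}^2\Lambda_{\mathbb C}$. ∎

**Lemma 9.** *The Taylor coefficients of the $p_\gamma$, in an algebraic frame of $\mathcal T$, form a tame set.*

*Proof.* We show that the holomorphic section $\exp p_\gamma$ of $\mathcal G$ is defined over $K[[z]]$. Then $p_\gamma \bmod z^k$ is a logarithm of a $K$-point of $G_k$, and Theorem 5 applies.

Put $\delta=N\gamma$ and $\chi(u,z)=\exp(\ell_\delta(z)\log u)$ for $u\in\mathbb C^\times$. By (6), $\exp p_\gamma(z)$ is the inverse of $\chi(z,z)$.

Let $\phi$ be one of the coordinates of an affine $K$-neighbourhood in $\mathcal G$ of the origin of $\mathcal G_o$. Modulo each power of $z$, the map $\chi$ is the algebraic lift of $\delta$. So $\phi\circ\chi\in K(u)[[z]]$.

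The theta functions $\theta_m(\tau,2\zeta)$ with half-integral characteristics give an algebraic projective embedding of the family. Along $\chi$ we have $\zeta=\delta\log u/2\pi i$ with $\delta\in S\mathbb Z^g$. Up to roots of unity, the terms of the theta series are
$$z^{S[n]/2}\,u^{2n\cdot\delta}\exp(\pi i\,\tau_0(z)[n]),\qquad n\in\tfrac12\mathbb Z^g,$$
where $S[n]=n^{\mathsf t}Sn$. Cauchy–Schwarz and integrality give $|2n\cdot\delta|\le bS[n]/2$ for a fixed integer $b$. After substituting $z=u^bz'$, these series are therefore convergent power series in $(u,z')$.

Write $\phi$ as a ratio of forms in the theta functions, with coefficients regular at $o$ and with denominator nonzero at the origin of the generic fibre. Then $\phi\circ\chi=F_1/F_2$ with $F_i\in\mathbb C\{u,z'\}$ and $F_2\neq0$. The expansion of this quotient lies in $K((u))[[z']]$. Hence
$$F_1^\sigma F_2=F_1F_2^\sigma\qquad\text{for all }\sigma\in\operatorname{Aut}(\mathbb C/K).$$

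Substitute $z'=u^j$, with $j$ so large that none of the finitely many denominators $F_2$ becomes zero. This shows that the point $\chi(u,u^{b+j})$ is defined over $K((u))$. So is its $(b+j)$-th multiple, which is $\chi(z,z)$ with $z=u^{b+j}$. ∎

### 3.2 Finite places

Let $v\mid p$ be a finite place of $K$. Let $\mathcal O_v$ be the ring of integers of a finite unramified extension of $K_v$ that splits the maximal torus in the reduction of $\mathcal G_o$. Let $X_v$ be the cocharacter lattice of that torus, and put $R=\mathcal O_v[[x]]$.

Expand affine coordinates of $\mathcal X$ near the section $o$ as power series in $z$. They become integral after a substitution $z=a_vx$. This gives a map $\operatorname{Spec}R\to\mathcal X$ parametrizing a disc $D_v=\{|x|<1\}$ about $o$. Shrinking the disc, we may assume that $\mathcal G_R$ is abelian away from $px=0$.

Outside a finite set $\Sigma$ of places, we can take $a_v=1$, and $\mathcal G_R$ is abelian away from $x=0$. We include the archimedean places in $\Sigma$.

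Each $\chi\in X_v$ lifts uniquely modulo all powers of the maximal ideal of $R$. Its derivative is an element $\ell_\chi\in\mathcal T\otimes R$. Homomorphisms of semiabelian schemes over a normal base extend from the generic fibre [FC, I.2.7]. Together with uniqueness of lifts, this has two consequences.

First, $X\subset X_v$, compatibly with the notation $\ell_\delta$. In particular $q\in\mathcal E\otimes R$.

Second, if $s\in D_v\setminus\{o\}$ is algebraic, every $e\in\operatorname{End}A_s$ acts on $X_v$, and
$$de(\ell_\chi(s))=\ell_{e\chi}(s).\tag{9}$$

Over $R$ the monodromy pairing takes values in divisors supported on the degeneracy locus, compatibly with base change [FC, III.10.1]. So the monodromy pairing of $A_s$ is a positive multiple of
$$Q_s=\lambda Q+Q_v,\qquad\lambda=-\log|x(s)|.$$
Here $Q_v$ is a fixed positive semidefinite real tensor, which is zero for $v\notin\Sigma$. The tensor $Q_s\in X_v^{\otimes2}\otimes\mathbb R$ is positive definite. Functoriality of the pairing gives
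$$(e\otimes1)Q_s=(1\otimes e^\dagger)Q_s.\tag{10}$$

**Lemma 10.**

1. *The Taylor coefficients in $z$ of the $\ell_\chi$, in an algebraic frame of $\mathcal T$, form a tame set.*
2. *If $0\ne\gamma\in X_v\otimes\overline{\mathbb Q}$ and $\eta\neq0$ is a rational section of $\omega$ over $\overline{\mathbb Q}$, then $\eta(\ell_\gamma)\not\equiv0$.*

*Proof.* (1) Let $\mathbb T=\{|u|=1\}$. Reducing $\chi$ modulo $x^k$ gives an analytic homomorphism $\mathbb T\to G_k^{\rm an}$ with derivative $\ell_\chi\bmod z^k$. By Theorem 6, it suffices to extend it to $\mathbb G_m^{\rm an}$.

Its projection to the maximal abelian quotient $B$ of $G_k$ is a cocharacter of the formal torus of $B$. This projection extends to $\mathbb G_m^{\rm an}$ by Raynaud's uniformization [BL, §1]. The kernel of $G_k\to B$ is a product of copies of $\mathbb G_m$ and $\mathbb G_a$, and its torsors over $\mathbb G_m^{\rm an}$ are trivial. So the extended projection lifts to an analytic map $\tilde\chi:\mathbb G_m^{\rm an}\to G_k^{\rm an}$ with $\tilde\chi(1)=0$.

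Consider the cocycle $\tilde\chi(uu')-\tilde\chi(u)-\tilde\chi(u')$. Its multiplicative components are units on $(\mathbb G_m^{\rm an})^2$, hence monomials. They equal $1$ on $u=1$ and on $u'=1$, so they are trivial.

For an additive component $\beta(u,u')$, let $b(u)$ be its constant term in $u'$. Taking constant terms in the third variable of the cocycle identity gives
$$\beta(u,u')=b(u)+b(u')-b(uu').$$
So we can correct $\tilde\chi$ to a homomorphism. On $\mathbb T$ it differs from the given one by a homomorphism into the kernel. Such a homomorphism is an algebraic cocharacter, and so it extends too.

(2) Over the punctured disc $D_v^*$, each $\chi$ defines a map $\mathbb T\times D_v^*\to A^{\rm an}$. Pull back relative de Rham classes and take the coefficient of $du/u$. By functoriality of the Gauss–Manin connection, this is a horizontal functional on $H^1_{\rm dR}$. It restricts to $\ell_\chi$ on $\omega$. Extend the construction linearly to $\gamma$.

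If this functional kills $\eta$, it kills all Gauss–Manin derivatives of $\eta$. These span $H^1_{\rm dR}$ generically, since the monodromy is irreducible. Then $\ell_\gamma=0$. But for $\chi$ in a basis of $X_v$, the $\ell_\chi$ are linearly independent modulo the maximal ideal of $R$. Hence $\gamma=0$. ∎

## 4. Proof of Theorem 4

Let $s\in U(\overline{\mathbb Q})$ with $\operatorname{End}A_s\ne\mathbb Z$, and put $d=\max(3,[K(s):\mathbb Q])$. We work over a number field $E$ of degree $\ll d$ over which $s$ and all endomorphisms of $A_s$ are defined. A place $w\mid v$ of $E$ has weight $n_w=[E_w:\mathbb Q_w]/[E:\mathbb Q]$. It gives an embedding in $\mathbb C_v$, which we suppress.

At archimedean places, rescale $z$ to a coordinate $x$ with $D_v=\{|x|<1\}$. Put $\lambda_w=-\log|x(s)|_w$ if $s\in D_v$ under $w$, and $\lambda_w=0$ otherwise. These are local heights for the divisor $o$. Since ample heights are comparable, we may take
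$$h=3+\sum_w n_w\lambda_w,\qquad H=\log(dh).$$
The local height of $s$ at any one place, relative to any fixed point of $C\setminus U$, is $\ll dh$.

The Faltings height of $A_s$ is $\ll h$. The endomorphism estimate of Masser and Wüstholz ([MW]; see also [GR]) bounds the discriminant of $\operatorname{End}A_s$ by $(dh)^c$. It therefore suffices to prove
$$h\le(dH)^c,\tag{11}$$
which implies $h\le d^{c'}$.

By Minkowski's second theorem there is an endomorphism $e\notin\mathbb Z$ with $\|e\|\le(dh)^c$. Replacing it by $e+e^\dagger$ or $e-e^\dagger$, we may assume $e^\dagger=\epsilon e$ with $\epsilon=\pm1$. Adjoin its eigenvalues to $E$.

Give each vector bundle on $C$ norms coming from an integral model and from continuous Hermitian metrics. Two choices differ by bounded factors, at finitely many places $v$. For a nonzero vector $y$ in a fibre $\mathcal V_s$, put
$$\mathrm{ht}(y)=\sum_w n_w\log\|y\|_w .$$
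This is the height of the point $[y]$, in the bundle of lines of $\mathcal V$, relative to $\mathcal O(1)$. Hence $\mathrm{ht}(y)\ge-c_{\mathcal V}h$. If $\mathcal V^\vee$ is ample, then also $h\ll\max(1,\mathrm{ht}(y))$.

The endomorphism $e$ extends to the semiabelian model of $A_s$. This fact and (8) give, for its action on $\omega_s$,
$$\sum_w n_w\log^+\|e^*\|_w\ll H.\tag{12}$$

### Step 1. An eigenform of small height

Let $\mathcal F=L\otimes W\subset\omega$ be as in (A2). All Harder–Narasimhan slopes of $\mathcal Hom(\mathcal F,\omega/\mathcal F)$ are negative, so its dual is ample [Har]. If the map $\mathcal F_s\to(\omega/\mathcal F)_s$ induced by $e^*$ is nonzero, then (12) gives $h\ll H$, and we are done.

So assume that $e^*$ preserves $\mathcal F_s$. The bundle $\mathcal End(\mathcal F)=\operatorname{End}(W)\otimes\mathcal O_C$ is *trivial*. Thus (12) says that the matrix of $e^*$ in a fixed basis of $W$ has height $\ll H$.

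Fix a rational section generating $L$ at $o$. We may take the discs $D_v$, for $v\in\Sigma$, so small that it generates $L$ on them. This identifies $W$ with a fixed space of rational sections of $\omega$. Cramer's rule gives $0\ne\eta\in W\otimes E$ and $\mu\in E$ with
$$e^*\eta_s=\mu\,\eta_s,\tag{13}$$
where $\mu$ and the coordinates of $\eta$ have height $\ll H$.

### Step 2. At archimedean places, $\lambda_w\le(dH)^c$

Assume $s\in D_v$. The map $e-\mu$ on $\Lambda_{\mathbb C}$ has rank at least $2$. Indeed, otherwise $\mu$ has multiplicity at least $2g-1>g$, so it is rational. Then $e-\mu$ is a nonzero endomorphism of a rational Hodge structure of odd weight, and its rank is even, a contradiction.

By (8), there are therefore independent vectors $\gamma_1,\gamma_2\in(e-\mu)(\Lambda\otimes E)$ with coordinates of height $\ll H$. By (13), both functions $\eta(\pi_{\gamma_i})$ vanish at $s$.

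If $N\gamma_1=0$, put $\Psi=\eta(\pi_{\gamma_1})=\eta(p_{\gamma_1})$. Otherwise put
$$\begin{aligned}\Psi&=\eta(\pi_{\gamma_1})\,\eta(\ell_{N\gamma_2})-\eta(\pi_{\gamma_2})\,\eta(\ell_{N\gamma_1})\\&=\eta(p_{\gamma_1})\,\eta(\ell_{N\gamma_2})-\eta(p_{\gamma_2})\,\eta(\ell_{N\gamma_1}),\end{aligned}$$
where the logarithms cancel by (6). In both cases $\Psi(s)=0$.

We claim that $\Psi\not\equiv0$. The monodromy orbit of a nonzero class $\eta_z$ is Zariski dense in $\Lambda_{\mathbb C}^\vee$, which settles the first case. In the second case, $\Psi\equiv0$ would give $\gamma_1\cdot N\gamma_2=\gamma_2\cdot N\gamma_1$ in $\operatorname{Sym}^2\Lambda_{\mathbb C}$. By unique factorization, $N\gamma_1$ would be a multiple of $\gamma_1$. It would then be zero, since $N$ is nilpotent.

The $\ell_\delta$ have algebraic Taylor coefficients. By Lemma 9, $\Psi$ is thus a linear combination, with coefficients of height $\ll H$, of fixed series whose Taylor coefficients form a tame set. Lemma 7 gives the bound.

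### Step 3. Finite places

Define
$$\Phi=de\otimes1-\epsilon\,(1\otimes de):\ \mathcal E_s\to(\mathcal T\otimes\mathcal T)_s .$$
This map is nonzero. Otherwise $de(y)\otimes y=\epsilon\,y\otimes de(y)$ for all $y$, so $de$ is a nonzero scalar and $\epsilon=1$. Since $e=e^\dagger$, this scalar is real, which forces $e\in\mathbb Z$.

**Claim.** *Let $w\mid v$ be finite, with $s\in D_v$. Then either $\Phi(q(s))=0$ in $\mathbb C_v$, or else $v\in\Sigma$ and $\lambda_w\le(dH)^c$.*

By (9), the first alternative follows from
$$(e\otimes1-\epsilon\,(1\otimes e))\,Q=0\quad\text{in }X_v\otimes X_v.\tag{14}$$
If $v\notin\Sigma$, this is (10). If $e$ acts on $X_v$ as a scalar $m$, then (10) gives $m=\epsilon m$, and (14) holds again.

It remains to treat $v\in\Sigma$ with $e$ non-scalar on $X_v$. We may assume $\lambda_w\ge1$, so that
$$Q+Q_v\le Q_s\le\lambda_w(Q+Q_v).$$
By (10), $e$ is self-adjoint or skew-adjoint for the Euclidean structure defined by $Q_s$. Its eigenvalues are bounded by $\|e\|$. So its integer matrix in a fixed basis of $X_v$ has entries $\ll\|e\|\lambda_w^{1/2}$.

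For some basis vector $\chi$, the element $\gamma=(e-\mu)\chi$ is nonzero, and its coordinates have height $\ll H$. By (9) and (13), $\eta(\ell_\gamma)$ vanishes at $s$. Lemmas 10 and 7 give $\lambda_w\le(dH)^c$, proving the claim.

### Step 4. An auxiliary section

Fix an integer $k\ge c_{\mathcal T\otimes\mathcal T}+1$. For $M\ge0$, let $\mathcal E_M$ be the vector bundle that equals $\mathcal E$ away from $o$ and has completed stalk
$$z^k\widehat{\mathcal E}_o+z^{-M}K[[z]]\,q$$
at $o$. Sections $\phi$ of its dual satisfy $\operatorname{ord}_o\phi(q)\ge M$.

Let $\mathcal H$ be a very ample line bundle on $C$. The finite-dimensional spaces $H^0(\mathcal E_M^\vee\otimes\Omega_C^1\otimes\mathcal H)$ decrease with $M$, and their intersection is zero by Lemma 8. Fix $M$ for which this space vanishes. Serre duality gives $H^1(\mathcal E_M\otimes\mathcal H^{-1})=0$, so $\mathcal E_M$ is globally generated.

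Fix a basis of $H^0(\mathcal E_M)$. None of these choices depends on $s$. Since $\Phi\neq0$, some basis element $P$ has $y=\Phi(P(s))\ne0$.

The section $P$ has a pole of order at most $M$ at $o$ and no other pole. So at every place
$$\log\|y\|_w\le\log\|\Phi\|_w+M\lambda_w+c_v,$$
with $c_v=0$ for almost all $v$.

We can also write $P=b(z)q+z^kP'$ with $b\in z^{-M}K[z]$ and $P'\in\widehat{\mathcal E}_o$. At a finite place, $z^MP$ and $q$ lie in $\mathcal E\otimes R[1/p]$, and for almost all $v$ they lie in $\mathcal E\otimes R$. The same is then true of $P'$. So whenever the first alternative of the claim holds,
$$\log\|y\|_w\le\log\|\Phi\|_w-k\lambda_w+c_v .$$

All other places with $\lambda_w>0$ lie above $\Sigma$, so their weights have bounded sum. By Steps 2 and 3, they satisfy $\lambda_w\le(dH)^c$. Summing over all places and using (12), we obtain
$$-(k-1)h\le\mathrm{ht}(y)\le-kh+O\big((dH)^c\big).$$
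This proves (11), and hence Theorem 4. ∎

## 5. Finiteness

Let $\mathrm{LG}$ be the Lagrangian Grassmannian of $\mathbb C^{2g}$.

**Lemma 11.** *If $m\in M_{2g}(\mathbb C)$ is not scalar, then $Y_m=\{F\in\mathrm{LG}:mF\subset F\}$ has codimension at least $g-1$.*

*Proof.* The locus in $\mathbb P(M_{2g}/\mathbb C)$ where $\dim Y_m$ is maximal is closed and $\mathrm{Sp}_{2g}$-stable. By Borel's fixed point theorem it contains a highest weight line.

The representation $M_{2g}/\mathbb C$ is the sum of $\operatorname{Sym}^2$ and the primitive part of $\wedge^2$. So we may take $m=a\otimes a$ or $m=a\wedge b$, with $a,b$ independent. In either case every $F\in Y_m$ contains a line in the plane spanned by $a$ and $b$. Containing a given line is a condition of codimension $g$. ∎

### Proof of Theorem 2 for families over $\overline{\mathbb Q}$

The geometric generic fibre has endomorphism ring $\mathbb Z$, so every exceptional point $s$ is algebraic. By Theorem 4 and Northcott's theorem, it suffices to bound its degree $d$.

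Cover $U(\mathbb C)$ by finitely many discs and sectors $\Omega$, and trivialize homology on each. By (7), we can arrange that the Hodge filtration $F:\Omega\to\mathrm{LG}$ is definable in $\mathbb R_{\rm an,exp}$. Then so is
$$Z=\{(m,t)\in M_{2g}(\mathbb R)\times\Omega:\ m\text{ is not scalar},\ mF(t)\subset F(t)\}.$$

Some $\Omega$ contains $\gg d$ conjugates of $s$ over $K$. By Theorem 4 and (8), each conjugate $t$ gives a point $(m,t)\in Z$ with $m$ integral and with entries at most $T=d^c$.

We use the Habegger–Pila form of the Pila–Wilkie theorem [HP2, Corollary 7.2]. It says that if points of $Z$ with $m$ rational of multiplicative height at most $T$ have more than $c(Z,\varepsilon)T^\varepsilon$ distinct coordinates $t$, then $Z$ contains a continuous path on which $m$ is semialgebraic and $t$ is non-constant. For large $d$ such a path therefore exists.

The matrices on this path lie in a complex algebraic set of dimension at most one. By Lemma 11, the corresponding $F(t)$ lie in a subvariety of $\mathrm{LG}$ of codimension at least $g-2\ge1$. There are uncountably many such $t$, so this subvariety contains every analytic continuation of $F$. This contradicts the Zariski density of the monodromy. ∎

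### Proof of Theorem 2 over $\mathbb C$

We may assume that the polarization is principal. Let $Y\subset\mathcal A_g$ be the closure of the image of $U$. Let $V$ be the smallest subvariety defined over $\overline{\mathbb Q}$ that contains $Y$.

Suppose $\dim V=1$. Spread out the family and specialize at a general $\overline{\mathbb Q}$-point. Conditions (A1) and (A2) persist, since Harder–Narasimhan filtrations specialize generically. The new family still dominates $V=Y$, so it has dense monodromy. The previous case applies.

Suppose $\dim V\ge2$. By Lemma 11, each exceptional point lies in a special subvariety of codimension at least $2$, and special subvarieties are defined over $\overline{\mathbb Q}$. Spread $Y$ out to a family of curves $\mathcal Y$ over a $\overline{\mathbb Q}$-variety, with a dominant map $\mathcal Y\to V$.

The exceptional points give closed points of the generic fibre, which have codimension one in $\mathcal Y$. All but finitely many lie in the flat locus of $\mathcal Y\to V$, so their images have codimension at most one in $V$. As $V$ is Hodge generic, each such image is the generic point of a divisor of $V$ contained in a special subvariety of codimension at least $2$.

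Such a divisor has positive dimension and is weakly optimal in $V$. By geometric Zilber–Pink ([DR], [Gao, Theorem 8.2]), the weakly special closures of weakly optimal subvarieties are orbits of normal subgroups within finitely many Shimura subdata. Since $\mathrm{Sp}_{2g}$ is almost simple, the subdata arising from our divisors are proper. So the divisors lie in finitely many proper special subvarieties, each of which meets $Y$ in a finite set. ∎

### Proof of Corollary 3

(1) Move the non-unipotent points to $0$ and $\infty$. A base change $t\mapsto t^n$ then gives a semiabelian scheme over $\mathbb P^1$. Some fibre is not proper, because the monodromy is nontrivial. Condition (A2) holds because vector bundles on $\mathbb P^1$ are sums of line bundles $\mathcal O(a)$.

(2) The local monodromies are unipotent by the Picard–Lefschetz formula. The monodromy on vanishing cohomology is Zariski dense by [De1, Théorème 5.10]. Apply (1).

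(3) A complex abelian variety of odd dimension with endomorphism ring $\mathbb Z$ has Hodge group $\mathrm{Sp}_{2g}$ [Ri, Theorem 1]. It therefore lies in no proper special subvariety. ∎

### Proof of Theorem 1

If $\deg f$ is odd, a Möbius transformation sending a root of $f$ to $\infty$ lowers the degree by one. So assume $\deg f=2g\ge6$.

For finite $t$ the curve has at worst one node, so the local monodromy is unipotent away from $\infty$. By the theorem of J.-K. Yu (see [Hal]), the monodromy modulo every odd prime is the full symplectic group. Hence it is Zariski dense, and Corollary 3(1) applies. ∎
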